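\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pfd}{\mathrm{perfd}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Almost purity with arbitrary branch locus]
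{Almost purity with arbitrary branch locus and decompletion of perfectoid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study extensions of perfectoid and Witt-perfect rings whose branch locus is not confined to $p=0$. We prove that the normalization of a perfectoid ring in a finite \'etale cover of a quasi-compact open subset is almost finite \'etale. This was known modulo powers of $p$, and it answers a question of Andr\'e. We also extend the decompletion theorem of Nakazato and Shimomoto to maps whose generic fiber is only almost finite \'etale. As an application, we give a necessary and sufficient condition for almost purity over a Witt-perfect ring, and we show that the condition can fail.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \textit{almost purity theorem} extends a finite \'etale cover of the generic fiber of a perfectoid ring to an almost finite \'etale cover of the ring itself. Davis and Kedlaya \cite{DK15} carried it over to \textit{Witt-perfect} rings, which need not be complete. Nakazato and Shimomoto \cite{NS20} derived this version from a general theorem comparing a ring map with its completion. These results require the map to be \'etale after inverting $p$.

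When further ramification is allowed, the known conclusion is weaker. Andr\'e's perfectoid Abhyankar lemma \cite[Th\'eor\`eme 0.3.1]{An18} and its generalization by Bhatt and Scholze \cite[Theorem 10.9]{BS22} give an extension that is almost finite \'etale \textit{modulo $p^n$} for every $n$. Andr\'e asked in \cite[\S 0.3]{An18} whether the reduction modulo $p^n$ can be removed. Our aim is to answer this question affirmatively, and then to determine what survives without completeness.

\textbf{Notation}: We fix a prime $p$. Rings are commutative and unital, and completions are separated. Perfectoid rings are the integral ones of \cite{BMS18}; they may have $p$-torsion. We write $S_\pfd$ and $J_\pfd$ for the perfectoidization of an algebra and of an ideal (Theorem \ref{BS}). As in \cite{NS20}, $A^+_B$ and $A^*_B$ denote the integral closure and the complete integral closure of $A$ in $B$.

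The main results are the following; see Theorems \ref{purity}, \ref{decompletion}, \ref{witt} and \ref{counter}.

\begin{maintheorem}\label{M1}
Let $R$ be a perfectoid ring, let $J\subset R$ be a finitely generated ideal, and put $U:=\Spec R\setminus V(J)$. Then $J_\pfd^2=J_\pfd$, and the following assertions hold.
\begin{enumerate}
\item If $S$ is an integral $R$-algebra that is finite \'etale over $U$, then $R\to S_\pfd$ is $J_\pfd$-almost finite \'etale.
\item If $Y\to U$ is finite \'etale, then the integral closure of $R$ in $\Gamma(Y,\mathcal O_Y)$ is $J_\pfd$-almost finite \'etale over $R$.
\end{enumerate}
\end{maintheorem}

Neither the ideal $J_\pfd^2$ nor any tensor product is completed here. In general $J_\pfd$ cannot be replaced by a larger ideal (Remark \ref{sharp}). Andr\'e's question is a special case (Corollary \ref{andre}).

The next result extends \cite[Main Theorem 2]{NS20}. The condition $(*)$ imposed there is replaced by a condition $(\dagger)$; see Definition \ref{dagger}. It holds whenever $A_0\to B_0$ is almost finite \'etale. It also follows from $(*)$, even if the generic fiber in $(*)$ is only assumed to be almost finite \'etale (Proposition \ref{stardagger}).

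\begin{maintheorem}\label{M2}
Let $A_0\to B_0$ be a ring map, let $t\in A_0$, and let $I=I^2$ be an ideal of $A_0$. Assume $(\dagger)$, and let $\widehat{A_0}$, $\widehat{B_0}$ be the $t$-adic completions. Then the following assertions hold.
\begin{enumerate}
\item $B_0\otimes_{A_0}\widehat{A_0}[\frac1t]\to\widehat{B_0}[\frac1t]$ is an $I$-almost isomorphism.
\item $\widehat{A_0}\to\widehat{B_0}$ satisfies $(\dagger)$.
\item $B_0$ is $I$-almost finite projective over $A_0$ if and only if $\widehat{B_0}$ is so over $\widehat{A_0}$.
\item $B_0$ is $I$-almost finite \'etale over $A_0$ if and only if $\widehat{B_0}$ is so over $\widehat{A_0}$.
\end{enumerate}
\end{maintheorem}

Together, these results give almost purity for Witt-perfect rings with respect to any idempotent ideal.

\begin{maintheorem}\label{M3}
Let $A_0$ be a $p$-torsion free Witt-perfect ring, integrally closed in $A_0[\frac1p]$, and let $I=I^2$ be an ideal of $A_0$. Let $B_0$ be a $p$-torsion free integral $A_0$-algebra, integrally closed in $B_0[\frac1p]$. Then the following conditions are equivalent.
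\begin{itemize}
\item[$(a)$] $A_0\to B_0$ is $I$-almost finite \'etale.
\item[$(b)$] $A_0[\frac1p]\to B_0[\frac1p]$ is $I$-almost finite \'etale, and $A_0[\frac1h]\to B_0[\frac1h]$ is finite \'etale for every $h\in I$.
\end{itemize}
The first half of $(b)$ cannot be omitted, even if $(a)$ is only required modulo $p$.
\end{maintheorem}

If $I\subset\sqrt{pA_0}$, the second half of $(b)$ follows from the first. The case $I=\sqrt{pA_0}$ with finite \'etale generic fiber is the almost \'etaleness statement of \cite[Theorem 5.9]{NS20}. The example behind the last assertion contradicts the Witt-perfect Abhyankar lemma stated in \cite[Main Theorem 2]{NS23}; see Remark \ref{NSremark}.

The paper is organized as follows.

In \S 2, we collect facts on almost finite \'etale algebras and state the results of Bhatt and Scholze on which we rely.

In \S 3, we prove the key result, Theorem \ref{fixed}. Let $\sigma$ be an automorphism of prime order of a perfectoid ring. If the ideal generated by the elements $\sigma(x)-x$ contains a power of an element $h$ of the base, then it contains $(h)_\pfd$. To see this, we approximate $(h)_\pfd$ modulo each $p^n$ by a \textit{single} element $\sigma(x)-x$, and we assemble the approximations into two lacunary series.

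In \S 4, we prove Main Theorem \ref{M2}. No perfectoid theory is used there.

In \S 5, we prove Main Theorems \ref{M1} and \ref{M3}. Earlier work is discussed further in \S 6.

\section{Notation and preliminaries}

\subsection{Almost finite \'etale algebras}
For an $A$-algebra $B$, let $\mu:B\otimes_AB\to B$ be the multiplication. A \textit{diagonal element for} $a\in A$ is an element $e\in B\otimes_AB$ with $\mu(e)=a$ and $e\cdot\Ker\mu=0$.

\begin{definition}
For an $A$-module $M$, let $\cP(M/A)$ be the ideal of all $a\in A$ such that $a\cdot\id_M$ factors through a finite free $A$-module. Let $\cE(B/A)$ be the ideal of all $a\in\cP(B/A)$ that admit a diagonal element. Let $I=I^2$ be an ideal of $A$. We call $M$ \textit{$I$-almost finite projective} if $I\subset\cP(M/A)$, and we call $B$ \textit{$I$-almost finite \'etale} if $I\subset\cE(B/A)$.
\end{definition}

For a basic setup these are the usual notions \cite[Lemma 2.4.15, Propositions 2.4.18 and 3.1.4]{GR03}, but we do not assume that $I$ is flat. An \textit{$I$-almost isomorphism} is a map whose kernel and cokernel are killed by $I$. Over an $A$-algebra $A'$, ``$I$-almost'' refers to $IA'$.

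Both notions are stable under base change. If $a\in\cE(B/A)$, then $B[\frac1a]$ is finite \'etale over $A[\frac1a]$. If $t$ is a nonzero divisor on a module $N$, then $\cP(M/A)$ kills the $t$-power torsion of $M\otimes_AN$. For an ideal $K\subset A$, one has
\begin{equation}\label{cyclic}
\cP((A/K)/A)=K+\Ann(K).
\end{equation}

\begin{lemma}\label{basic}
Let $B$ be an $A$-algebra and let $I=I^2\subset A$.
\begin{enumerate}
\item If $a\in\cP(B/A)$, then every element of $aB$ is integral over $A$.
\item Let $A\to A'$ and $B\to B'$ be compatible ring maps that are $I$-almost isomorphisms. Then $B$ is $I$-almost finite \'etale over $A$ if and only if $B'$ is so over $A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$: Choose a finitely generated submodule $N\subset B$ containing $1$ and $aB$. Then $abN\subset N$ for all $b\in B$, and the determinant trick applies.

$(2)$: Let $f:M\to N$ be an $I$-almost isomorphism and $\ep_1,\ep_2\in I$. Sending $n$ to $\ep_1m$, where $f(m)=\ep_2n$, defines a linear map whose composites with $f$ are $\ep_1\ep_2$. It follows that $B\otimes_AB\to B'\otimes_{A'}B'$ is an $I$-almost isomorphism. Hence factorizations through free modules and diagonal elements can be transported in both directions, at the cost of a bounded number of arbitrary factors from $I$. Since $I=I^2$, this suffices.
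\end{proof}

\begin{lemma}\label{rigid}
Let $A$ be reduced and let $f:B\to C$ be a map of $I$-almost finite \'etale $A$-algebras. If $f[\frac1h]$ is bijective for all $h$ in a generating set of $I$, then $f$ is an $I$-almost isomorphism.
\end{lemma}

\begin{proof}
Call an element \textit{torsion} if it is killed by a power of each of these $h$. Torsion elements of $A$ are killed by $I$, because $A$ is reduced. Hence the same holds in $B$ and $C$. In particular $I\cdot\Ker f=0$.

Let $\sum x_j\otimes y_j\in B\otimes_AB$ be a diagonal element for $\ep\in I$. For $\ep'\in I$, write $\ep'\id_C=\sum c_i\varphi_i$ with $c_i\in C$ and linear forms $\varphi_i:C\to A$. The maps
$$\psi_i:C\to B,\qquad c\mapsto\textstyle\sum_j\varphi_i(f(y_j)c)\,x_j$$
are $B$-linear, and $\sum_ic_if(\psi_i(c))=\ep\ep'c$. The element $c_if(\psi_i(c))-f(\psi_i(c_ic))$ is torsion, since $c_i$ comes from $B$ after inverting any $h$. So $I^3=I$ kills the cokernel of $f$.
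\end{proof}

For an automorphism $\sigma$ of a ring $T$, let $I_\sigma\subset T$ be the ideal generated by $(\sigma-1)T$. The next lemma is a classical computation of Galois theory; compare \cite{CHR65} and \cite[\S 1.9]{An18}.

\begin{lemma}\label{galois}
Let a finite group $G$ act on a ring $T$ and let $H\subset G$ be a subgroup. There is $N>0$, depending only on $|G|$, with the following property. If $\ep\in T^G$ lies in $I_\sigma$ for all $\sigma\ne1$, then $\ep^N\in\Tr_H(T)$ and $\ep^N\in\cE(T^H/T^G)$. Here $\Tr_H:=\sum_{\tau\in H}\tau$.
\end{lemma}

\begin{proof}
Define $\mu_\sigma:T\otimes_{T^G}T\to T$ by $x\otimes y\mapsto x\sigma(y)$. For $\sigma\neq1$, write $\ep=\sum a_j(b_j-\sigma b_j)$. The element $\sum(a_j\otimes b_j-a_j\sigma(b_j)\otimes1)$ is sent to $\ep$ by $\mu_1$ and to $0$ by $\mu_\sigma$. Let $\sum x_i\otimes y_i$ be the product of these elements over all $\sigma\ne1$. Then $\sum x_iy_i=\eta:=\ep^{|G|-1}$, and $\sum x_i\sigma(y_i)=0$ for $\sigma\ne1$.

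Put $v_i:=\Tr_H(y_i)$. Then $\eta=\sum\tau(x_i)v_i$ for all $\tau\in H$. Taking the product over $\tau$, we see that $\eta^{|H|}$ lies in the ideal of $T^H$ generated by the $v_i$. So $\eta^{|H|}=\Tr_H(z)$ for some $z\in T$.

Put $u_i:=\Tr_H(zx_i)$ and $\delta:=\eta^{|H|+1}$. Expanding, we find that $\sum u_i\sigma(v_i)$ is $\delta$ for $\sigma\in H$ and $0$ otherwise. Thus, with $\Tr:=\sum_{\sigma\in G/H}\sigma:T^H\to T^G$,
$$\delta b=\textstyle\sum u_i\Tr(v_ib)=\sum v_i\Tr(u_ib)\qquad(b\in T^H).$$
So $\delta\in\cP(T^H/T^G)$. For $e:=\sum u_i\otimes v_i$, the same formulas give
$$\delta(b\otimes1)e=\textstyle\sum_{i,j}u_j\otimes\Tr(v_jbu_i)v_i=\delta(1\otimes b)e.$$
Hence $\delta e$ is a diagonal element for $\delta^2$.
\end{proof}

We will use the \textit{valuative criterion} \cite[Theorem 6.8.3]{HS06}: an element $b$ of a ring $B$ is integral over an ideal $\fq$ if and only if $b\in\fq V$ for every map from $B$ to a valuation ring $V$. One may assume that $V$ has algebraically closed fraction field.

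\subsection{Perfectoid rings and their ideals}
Let $R$ be a perfectoid ring. We write $R=W(R^\flat)/(\xi)$ with $\xi=[\varpi]-pu$, where $\varpi\in R^\flat$ and $u$ is a unit. Tilting identifies perfectoid $R$-algebras $S$ with $\varpi$-adically complete perfect $R^\flat$-algebras $S^\flat$. One has $S=W(S^\flat)/(\xi)$, $S/(p)=S^\flat/(\varpi)$ and $\varpi^\sharp S=pS$. Moreover, $S$ is reduced and $p$-adically complete. See \cite[\S 2.1]{CS24} for these facts.

For a $\varpi$-adically closed radical ideal $\fb\subset S^\flat$, put
$$\fb^\sharp:=\Big\{\sum_{i\ge0}p^ib_i^\sharp\ \Big|\ b_i\in\fb\Big\}=\Ker\big(S\to W(S^\flat/\fb)/(\xi)\big).$$
These are exactly the ideals of $S$ with perfectoid quotient (see \cite{DI23} and \cite[\S 4]{IN26a}). They are closed and radical. A map of perfectoid rings kills $\fb^\sharp$ if and only if its tilt kills $\fb$.

\begin{theorem}[Bhatt--Scholze]\label{BS}
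Let $R$ be a perfectoid ring and let $J\subset R$ be a finitely generated ideal.
\begin{enumerate}
\item Every integral $R$-algebra $S$ has an initial map $S\to S_\pfd$ to a perfectoid ring. The map $R\to(R/J)_\pfd$ is surjective; its kernel is denoted by $J_\pfd$.
\item Let $S\to S'$ be a map of integral $R$-algebras that is an isomorphism outside $V(J)$. Then $J_\pfd$ kills the kernel and cokernel of $S_\pfd\to S'_\pfd$.
\item Let $S$ be finite and finitely presented over $R$, and \'etale outside $V(J)$. Then $S\to S_\pfd$ is an isomorphism outside $V(J)$. If a finite group $G$ acts on the $R$-algebra $S$ and makes it a $G$-Galois cover outside $V(J)$, then $J_\pfd$ kills the kernel and cokernel of $R\to(S_\pfd)^G$.
\end{enumerate}
\end{theorem}

Part $(1)$ is \cite[Theorems 7.4 and 10.11, Corollary 8.14]{BS22}. Part $(3)$ is contained in \cite[Theorem 10.9]{BS22}. Part $(2)$ follows from the excision square \cite[Corollary 8.12]{BS22} (see also \cite[Proposition 2.7]{IN26a}), which identifies the kernel and cokernel with those of $(S/JS)_\pfd\to(S'/JS')_\pfd$.

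If $\fa$ is a radical ideal of a ring $S$ and $t\in S$, then
\begin{equation}\label{radical}
\fa\cap t^{m+1}S\subset t^m\fa\qquad(m\ge0),
\end{equation}
because $t^{m+1}s\in\fa$ implies $(ts)^{m+1}\in\fa$.

\begin{lemma}\label{sum}
For $J=(h_1,\ldots,h_r)\subset R$, one has $J_\pfd=\sum_i(h_i)_\pfd$.
\end{lemma}

\begin{proof}
Write $(h_i)_\pfd=\fb_i^\sharp$. The ideal $\fb:=\sum\fb_i$ is stable under $p$-th roots, hence radical. By \eqref{radical}, each element of its closure has the form $\sum_n\varpi^nb_n$ with $b_n\in\fb$. Since the $\fb_i$ are closed, so is $\fb$. The ideal $W(\fb)$ equals $\sum W(\fb_i)+pW(\fb)$, and by iteration it equals $\sum W(\fb_i)$. So $\sum\fb_i^\sharp=\fb^\sharp$ has perfectoid quotient, and the assertion follows.
\end{proof}

\section{Perfectoid ideals and fixed loci}

In this section, $R$ is a perfectoid ring and $\xi=[\varpi]-pu$ is as above.

\subsection{Approximation by principal ideals}
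We first show that $(h)_\pfd$ is approximated by principal ideals, compatibly with automorphisms.

\begin{proposition}\label{approx}
Let $S$ be a perfectoid $R$-algebra, let $h\in S$, and write $(hS)_\pfd=\fb^\sharp$. For every finite set $F\subset\fb^\sharp$ and every $m\ge1$, there is $c\in\fb$ such that $F\subset((c^\sharp)^2,p^m)$. Moreover, the following assertions hold.
\begin{enumerate}
\item If $h$ comes from $R$, one can take $c$ in the image of $R^\flat$.
\item Let $\ell\ne p$ be a prime, let $R^\flat$ be an $\mathbb F_q$-algebra, and let $\zeta\in\mathbb F_q$ have order $\ell$. Let $\sigma$ be an $R$-automorphism of $S$ with $\sigma^\ell=1$ and $\sigma(h)=\zeta^\sharp h$. Then one can take $c$ with $\sigma(c)=\zeta'c$ for some $\zeta'\in\mathbb F_q$ of order $\ell$.
\end{enumerate}
\end{proposition}

The proof requires two lemmas. By a \textit{test ring} we mean a perfect valuation ring $V$ over $S^\flat$ in which $\varpi$ is not a unit.

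\begin{lemma}\label{skoda}
Let $a,b\in S^\flat$ and $n\ge1$. If $b\in(a,\varpi^n)V$ for every test ring $V$, then $b\in(a^{1/p^2},\varpi^{n/p^2})S^\flat$.
\end{lemma}

\begin{proof}
The hypothesis holds trivially when $\varpi$ is a unit in $V$. So $b$ is integral over $\fq:=(a,\varpi^n)$, and there is $d$ with $b^N\in\fq^{N-d}$ for all $N\ge d$. For large $k$ we have $p^k-d\ge2p^{k-2}$. Hence $b^{p^k}\in(a^{p^{k-2}},\varpi^{np^{k-2}})$, and we take $p^k$-th roots.
\end{proof}

The second lemma is a form of Scholze's approximation lemma. It uses the division algorithm of \cite[Lemma 3.3.8]{KL15}; compare \cite[Lemma 2.3.1]{CS24}. For $z=[\bar z]+pz'\in W(S^\flat)$, put
$$D(z):=[\bar z]+u^{-1}[\varpi]z'.$$
Then $D(z)\equiv z\pmod\xi$ and $D([c]z)=[c]D(z)$. The map $D$ commutes with maps of perfect $R^\flat$-algebras. Choose a lift $z$ of $h$, put $z_n:=D^n(z)$, and let $a_n\in S^\flat$ be the reduction of $z_n$ modulo $p$.

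\begin{lemma}\label{division}
Let $V$ be a test ring and let $n\ge1$.
\begin{enumerate}
\item Either $z_n\in[\varpi]^nW(V)$, or $z_n\in[a_n]W(V)^\times$.
\item One has $(a_n,\varpi^n)V=(a_{n'},\varpi^n)V$ for all $n'\ge n$. If $h$ maps to $0$ in $W(V)/(\xi)$, this ideal is $\varpi^nV$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$: We use induction, starting from the trivial case $n=0$. A Witt vector is a unit if and only if its reduction is a unit. So $D$ preserves units of $W(V)$, and the second alternative passes from $n$ to $n+1$. Suppose that $z_n=[\varpi]^ny$. If $\varpi$ divides $\bar y$, then $[\varpi]$ divides $D(y)$. Otherwise $\varpi=\bar ys$ for a nonunit $s$, and $D(y)=[\bar y](1+u^{-1}[s]y')$ gives the second alternative.

$(2)$: By $(1)$, the three ideals $(h,[\varpi]^n)$, $([a_n],[\varpi]^n)$ and $([a_{n'}],[\varpi]^n)$ of $W(V)/(\xi)$ coincide. So it suffices to prove the following: if $c,c'\in V$ divide $\varpi^n$ and $[c]$, $[c']$ generate the same ideal modulo $\xi$, then $cV=c'V$.

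If not, we may assume that $c\ne0$ and $c'=cs$ for a nonunit $s$. Then $[c](1-r[s])\in(\xi)$ for some $r$, so $[c]=\xi y$ for some $y$. Modulo $p$ this gives $c=\varpi\bar y$; in particular $\varpi\neq0$. Now $puy=[\varpi](y-[\bar y])$, so $[\varpi]$ divides $y$. Hence $[c/\varpi]\in(\xi)$. Repeating the argument, we get $c\in\varpi^{n+1}V$. This is impossible, since $c$ divides $\varpi^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
By the two lemmas,
\begin{equation}\label{chain}
a_n^{1/p^k}\in(a_{n'}^{1/p^{k+2}},\varpi^m)\qquad\text{whenever } n'\ge n\ge mp^{k+2}.
\end{equation}
Let $\fc$ be the set of $b\in S^\flat$ with the following property: for each $m$ there is $k$ such that $b\in(a_n^{1/p^k},\varpi^m)$ for all $n\gg0$. It is a closed radical ideal. We claim that
\begin{equation}\label{lift}
a_n^{1/p^k}\in\fc+\varpi^mS^\flat\qquad\text{whenever } n\ge mp^{k+2}.
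\end{equation}
Choose $n=n_0\le n_1\le\cdots$ with $n_j\ge(m+j)p^{k+2j+2}$, and put $c_0:=a_n^{1/p^k}$. By \eqref{chain}, we find inductively multiples $c_j$ of $a_{n_j}^{1/p^{k+2j}}$ with $c_{j+1}\equiv c_j\pmod{\varpi^{m+j}}$. Their limit lies in $(a_{n'}^{1/p^{k+2j+2}},\varpi^{m+j})$ for all $j$ and all $n'\ge n_j$. So it lies in $\fc$, which proves \eqref{lift}.

Next we show that $\fc=\fb$. The two lemmas also apply to the perfectoid quotients of $S$. Over $S^\flat/\fb$, where $h$ vanishes, they give $a_n\in(\varpi^{n/p^2})$. Hence $\fc$ maps to $0$ in $S^\flat/\fb$, that is, $\fc\subset\fb$.

Conversely, $a_n$ tends to $0$ in $S^\flat/\fc$ by \eqref{lift}. By Lemma \ref{division}, we get $z_n\in[\varpi]^nW(V)$ for every test ring $V$ over $S^\flat/\fc$. By Lemma \ref{skoda}, all Teichm\"uller coefficients of $z_n$ are then divisible by $\varpi^{n/p^2}$ in $S^\flat/\fc$. So $h$ is divisible by all powers of $p$ in $S/\fc^\sharp$. Thus $h\in\fc^\sharp$ and $\fb\subset\fc$.

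Modulo $p^m$, the elements of $F$ are combinations of finitely many $b_i^\sharp$ with $b_i\in\fb$. For some $k$ and all $n\gg0$, every $b_i$ lies in $(a_n^{1/p^k},\varpi^{p^m})$. By \eqref{lift}, for large $n$ there is $c_1\in\fb$ with $c_1\equiv a_n^{1/p^k}\pmod{\varpi^{p^m}}$. Since $b\equiv b'\pmod{\varpi^{p^m}}$ implies $b^\sharp\equiv b'^\sharp\pmod{p^m}$, we obtain $F\subset(c_1^\sharp,p^m)$. So $c:=c_1^{1/p}$ works.

For $(1)$, choose $z$ in $W(R^\flat)$ and construct $c_1$ in $R^\flat$. For $(2)$, replace $z$ by $\frac1\ell\sum_i[\zeta]^{-i}\sigma^i(z)$. Then $\sigma(a_n)=\zeta a_n$ for all $n$, and $\fb$ is $\sigma$-stable. So we may replace $c_1$ by its projection to the eigenspace of $\sigma$ with eigenvalue $\zeta^{1/p^k}$.
\end{proof}

\subsection{Two lacunary series}
The next proposition turns approximate generators into exact ones. It is elementary and does not involve perfectoid rings.

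\begin{proposition}\label{lacunary}
Let $S$ be a $p$-adically complete ring and let $\fa\subset S$ be a closed radical ideal. Let $E\subset\fa$ be a subset with the following property: for every finite set $F\subset\fa$ and every $m$, there is $e\in E$ with $F\subset(e^2,p^m)$. Put $n_k:=2^k-1$. Then for every finite set $F\subset\fa$, there are $e_0,e_1,\ldots\in E$ such that
$$F\subset\alpha\fa+\beta\fa,\qquad\text{where}\quad\alpha:=\sum_{k\text{ even}}p^{n_k}e_k,\quad\beta:=\sum_{k\text{ odd}}p^{n_k}e_k.$$
\end{proposition}

\begin{proof}
We construct finitely generated ideals $(F)=\ff_0\subset\ff_1\subset\cdots\subset\fa$ and elements $e_k\in E$ such that
\begin{equation}\label{step}
e_k\in\ff_{k+1},\qquad\ff_k\subset(e_k^2)+p^{n_{k+3}}\ff_{k+1}.
\end{equation}
Given $\ff_k$, choose $e_k\in E$ with $\ff_k\subset(e_k^2,p^{n_{k+3}+1})$. By \eqref{radical}, we have $\ff_k\subset(e_k^2)+p^{n_{k+3}}\fa$. So a suitable $\ff_{k+1}$ exists.

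Put $K:=(\alpha,\beta)$ and $b_k:=n_0+\cdots+n_k$, and note that $n_{k+1}-b_k=k+1>0$. We claim that
\begin{equation}\label{claim}
p^{b_k}e_k\in K+p^{n_{k+2}}S\qquad(k\ge0).
\end{equation}
For $k=0$, this holds because $\alpha\equiv e_0\pmod{p^{n_2}}$. Let $k\ge1$. The series in which $e_k$ occurs shows that
$$p^{n_k}e_k\in K+(e_0,\ldots,e_{k-2})+p^{n_{k+2}}S.$$
For $j\le k-2$, \eqref{step} gives $e_j\in\ff_{k-1}\subset(e_{k-1}^2,p^{n_{k+2}})$. It also gives $e_{k-1}\in(e_k,p^{n_{k+3}})$. Hence $e_j\in(e_{k-1}e_k,p^{n_{k+2}})$. So for some $s\in S$,
$$(p^{n_k}+se_{k-1})e_k\in K+p^{n_{k+2}}S.$$
Multiply by $p^{b_{k-1}}$ and apply \eqref{claim} for $k-1$. For some $s'\in S$ we get
$$(p^{b_k}+s'p^{n_{k+1}})e_k\in K+p^{n_{k+2}}S.$$
Since $n_{k+1}>b_k$, the first factor is $p^{b_k}$ times a unit. This proves \eqref{claim}.

Multiplying \eqref{claim} by $e_k$ and using \eqref{step}, we obtain
$$p^{b_k}\ff_k\subset K\fa+p^{n_{k+2}}\ff_{k+1}\subset K\fa+p\cdot p^{b_{k+1}}\ff_{k+1}.$$
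As $b_0=0$, iteration writes each $f\in F$ as $\sum_{k\ge0}p^k(\alpha x_k+\beta y_k)$ with $x_k,y_k\in\fa$. The series $\sum p^kx_k$ and $\sum p^ky_k$ converge in $\fa$, which completes the proof.
\end{proof}

\begin{corollary}\label{idempotent}
Let $J\subset R$ be finitely generated. Then $J_\pfd^2=J_\pfd$. For each $N\geq1$, the ideal $J_\pfd$ is generated by the $N$-th powers of its elements.
\end{corollary}

\begin{proof}
By Lemma \ref{sum}, it suffices to treat $\fa=(h)_\pfd$. By Proposition \ref{approx}, we may apply Proposition \ref{lacunary} with $E=\fa$. Since $\alpha,\beta\in\fa$, we get $\fa=\fa^2$. So each element of $\fa$ lies in $(F)^{2N}$ for some finite set $F\subset\fa$. Finally, $(F)^{2N}\subset(\alpha,\beta)^{2N}\subset(\alpha^N,\beta^N)$.
\end{proof}

\subsection{Fixed loci of automorphisms}

\begin{theorem}\label{fixed}
Let $T$ be a perfectoid $R$-algebra and let $\sigma$ be an $R$-automorphism of $T$ with $\sigma^\ell=1$ for a prime $\ell$. Let $h\in R$. If $I_\sigma$ contains a power of $h$, then it contains $(hT)_\pfd$.
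\end{theorem}

\begin{proof}
Since $T$ is complete, a series $\sum p^{n_k}e_k$ with all $e_k\in(\sigma-1)T$ lies in $(\sigma-1)T$. So Proposition \ref{lacunary} yields the following principle:
\begin{itemize}
\item[$\bullet$] if $\fa\subset T$ is a closed radical ideal and $E:=\fa\cap(\sigma-1)T$ has the property required in Proposition \ref{lacunary}, then $\fa\subset I_\sigma$.
\end{itemize}

First let $\ell\ne p$. Choose a finite field $\mathbb F_q$ of characteristic $p$ containing an element of order $\ell$. By faithful flatness, we may replace $R$ and $T$ by their tensor products with $W(\mathbb F_q)$ over $\mathbb Z_p$; these are again perfectoid. Then $T$ is the direct sum of the eigenspaces of $\sigma$. The eigenvectors with eigenvalue $\neq1$ lie in $(\sigma-1)T$ and generate $I_\sigma$. So a power of $h$ lies in $(s_1,\ldots,s_r)$ for such eigenvectors $s_i$. By Lemma \ref{sum}, we have $(hT)_\pfd\subset\sum(s_i)_\pfd$. By Proposition \ref{approx}(2), the principle applies to each $(s_i)_\pfd$. This settles the case $\ell\ne p$.

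Now let $\ell=p$, and write $\fa:=(hT)_\pfd=\fb^\sharp$. We claim that
\begin{equation}\label{wild}
d\in(\sigma-1)T^\flat+\varpi T^\flat\qquad\text{for every $\sigma$-invariant } d\in\fb.
\end{equation}
Let $\fq\subset T^\flat$ be the ideal generated by $(\sigma-1)T^\flat$, and let $\bar\fq$ be its closure. Both are stable under $p$-th roots, hence radical. The automorphism $\sigma$ acts trivially on the perfectoid ring $T/\bar\fq^\sharp$. So $h$ vanishes there, and $\fb\subset\bar\fq$. Choose $i\in\fq$ with $d\equiv i\pmod{\varpi^p}$, and put $\nu:=\prod_{j=0}^{p-1}\sigma^j(i)$. Then $\nu\in\fq$ is invariant and $d^p\equiv\nu\pmod{\varpi^p}$.

By Lemma \ref{galois}, a power of $\nu$ lies in the image of $\Tr=\sum_{j=0}^{p-1}\sigma^j$. This image is an ideal of the invariant ring of $T^\flat$ and is stable under $p$-th roots. So it contains $\nu^{1/p}$. In characteristic $p$ we have $\Tr=(\sigma-1)^{p-1}$, and \eqref{wild} follows.

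Let $F\subset\fa$ be finite and let $m\ge1$. By Proposition \ref{approx}(1), there is an invariant $c\in\fb$ with $F\subset(c^\sharp,p^m)$. Put $d:=c^{1/p^k}$, where $p^k\ge2(m+1)$. By \eqref{wild}, $d^\sharp\equiv\sigma(y)-y\pmod p$ for some $y\in T$. The element
$$e:=d^\sharp(\sigma(y)-y)=(\sigma-1)(d^\sharp y)$$
lies in $E$, and $e\equiv(d^\sharp)^2\pmod p$. Hence $c^\sharp\in(e,p)^{m+1}\subset(e^2,p^m)$. So the principle applies to $\fa$.
\end{proof}

\section{Almost finite \'etale extensions and completion}

In this section, $A_0\to B_0$ is a ring map, $t\in A_0$, and $I=I^2$ is an ideal of $A_0$. We put $A:=A_0[\frac1t]$ and $B:=B_0[\frac1t]$.

\subsection{The condition $(\dagger)$}

\begin{definition}\label{dagger}
We say that $A_0\to B_0$ satisfies $(\dagger)$ if $t$ is a nonzero divisor on $A_0$ and $B_0$, and for every $\ep\in I$ there is $c\geq0$ with $t^c\ep\in\cE(B_0/A_0)$.
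\end{definition}

For $t$-torsion free rings, $(\dagger)$ is necessary for $A_0\to B_0$ to be $I$-almost finite \'etale. The condition $(*)$ of \cite[Definition 4.3]{NS20} consists of the hypotheses of the next proposition, with ``finite \'etale'' in $(b)$.

\begin{proposition}\label{stardagger}
Let $t$ be a nonzero divisor on $A_0$ and $B_0$, and assume the following.
\begin{itemize}
\item[$(a)$] $(A_0,(t))$ is preuniform, that is, $t^d(A_0)^+_A\subset A_0$ for some $d$.
\item[$(b)$] $A\to B$ is $I$-almost finite \'etale.
\item[$(c)$] $B_0\subset(A_0)^*_B$.
\end{itemize}
Then $A_0\to B_0$ satisfies $(\dagger)$.
\end{proposition}

\begin{proof}
Fix $\ep_1,\ldots,\ep_4\in I$. It suffices to verify $(\dagger)$ for their product.

For $b\in B_0$, the element $t\ep_1b$ is integral over $A_0$. Indeed, the powers of $b$ lie in a finitely generated $A_0$-module $N\subset B$. By Lemma \ref{basic}(1), $t^l\ep_1N$ consists of elements integral over $A_0$ for some $l\ge1$. So $(t\ep_1b)^l$ is integral.

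Let $\varphi:B\to A$ be $A$-linear and let $\sum x_j\otimes y_j\in B\otimes_AB$ be a diagonal element for $\ep_2$. Choose $c$ such that $b':=t^c\sum\varphi(x_j)y_j\in B_0$. Let $V$ be a valuation ring over $A_0$ in which $t\ne0$, with fraction field $k$. If $\ep_2\ne0$ in $k$, then $B\otimes_Ak$ is finite \'etale over $k$, and $\ep_2b=\sum x_j\Tr(y_jb)$ in this algebra. Hence for $b\in B_0$,
$$t^{c+1}\ep_1\ep_2\varphi(b)=\Tr(t\ep_1b'b)\in V.$$
If $\ep_2=0$ in $k$, the left side lies in $V$ trivially. By the valuative criterion, it is integral over $A_0$. So $(a)$ gives $t^{c+d+1}\ep_1\ep_2\varphi(B_0)\subset A_0$.

Write $\ep_3\id_B=\sum b_i\varphi_i$ with $b_i\in B_0$ and linear forms $\varphi_i:B\to A$. By the above, $a:=t^{c'}\ep_1\ep_2\ep_3\in\cP(B_0/A_0)$ for some $c'$. Lift $t^{c''}$ times a diagonal element for $\ep_4$ to $e\in B_0\otimes_{A_0}B_0$, where $c''$ is large. Then $e\cdot\Ker\mu$ consists of $t$-power torsion, which is killed by $a$. So $ae$ is a diagonal element for $t^{c''}a\ep_4$.
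\end{proof}

\subsection{Decompletion}

\begin{theorem}\label{decompletion}
Assume that $A_0\to B_0$ satisfies $(\dagger)$. Then the assertions $(1)$--$(4)$ of Main Theorem \ref{M2} hold.
\end{theorem}

We need the following refinement of \cite[Lemma 5.8]{NS20}.

\begin{lemma}\label{glue}
Let $M$ be a module over a ring $C$, and let $t\in C$ be a nonzero divisor on both. Suppose that $t^c\ep_1,t^c\ep_2\in\cP(M/C)$ and $\ep_3\in\cP\big((M/t^{2c}M)/(C/t^{2c}C)\big)$. Then $\ep_1\ep_2\ep_3\in\cP(M/C)$.
\end{lemma}

\begin{proof}
Factor $t^c\ep_1\id_M$ as $M\xrightarrow{s_1}F_1\xrightarrow{\pi_1}M$, with $F_1$ finite free. By assumption, there are a finite free module $F$ and maps $\bar s:M\to F/t^{2c}F$ and $\pi:F\to M$ with $\pi\bar s\equiv\ep_3\pmod{t^{2c}}$. Lift $\bar s\pi_1$ to $\lambda:F_1\to F$. Then $\lambda s_1\equiv t^c\ep_1\bar s\pmod{t^{2c}}$. So $\lambda s_1=t^cs$ for a linear map $s:M\to F$ with $s\equiv\ep_1\bar s\pmod{t^c}$. Hence $\ep_1\ep_3\id_M=\pi s+t^cf$ for an endomorphism $f$ of $M$. After multiplication by $\ep_2$, both summands factor through finite free modules.
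\end{proof}

\begin{proof}[Proof of Theorem \ref{decompletion}]
The completions are $t$-torsion free. Let $a\in\cP(B_0/A_0)$. Completing a factorization of $a\cdot\id_{B_0}$, we see that $a\in\cP(\widehat{B_0}/\widehat{A_0})$. We also see that $a$ kills the kernel and cokernel of $B_0\otimes_{A_0}\widehat{A_0}\to\widehat{B_0}$. So if $e$ is a diagonal element for $a'$, then the image of $ae$ is a diagonal element for $aa'$ over $\widehat{A_0}$. Thus $\cE(B_0/A_0)^2$ maps into $\cE(\widehat{B_0}/\widehat{A_0})$. This proves $(1)$, $(2)$, and the ``only if'' parts of $(3)$ and $(4)$.

If $\widehat{B_0}$ is $I$-almost finite projective over $\widehat{A_0}$, then $B_0/(t^n)$ is so over $A_0/(t^n)$ for all $n$. By $(\dagger)$ and Lemma \ref{glue}, we get $I=I^3\subset\cP(B_0/A_0)$. This proves $(3)$.

Now let $\widehat{A_0}\to\widehat{B_0}$ be $I$-almost finite \'etale. Let $C$ be the quotient of $B_0\otimes_{A_0}B_0$ by its $t$-power torsion. This torsion is killed by $I$, by $(3)$. Regard $B_0$ as a quotient $C/K$ through $\mu$. By \eqref{cyclic} and $(\dagger)$, for each $\ep\in I$ we have $t^c\ep\in\cP(B_0/C)$ for some $c$. By \eqref{cyclic} and the diagonal elements modulo $t^n$, we have $\ep\in\cP\big((B_0/t^nB_0)/(C/t^nC)\big)$ for all $n$. Lemma \ref{glue} now shows that $I$ maps into $\cP(B_0/C)=K+\Ann(K)$.

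So for $\ep\in I$, there is $e\in B_0\otimes_{A_0}B_0$ such that $\mu(e)=\ep$ and $e\cdot\Ker\mu$ is $t$-power torsion. For any $\ep'\in I$, the product $\ep'e$ is a diagonal element for $\ep\ep'$. This proves $(4)$.
\end{proof}

\section{The almost purity theorems}

\subsection{Perfectoid rings}

\begin{theorem}[Almost purity]\label{purity}
Let $R$ be a perfectoid ring, let $J\subset R$ be a finitely generated ideal, and put $U:=\Spec R\setminus V(J)$. Let $S$ be an integral $R$-algebra that is finite \'etale over $U$. Then the following assertions hold.
\begin{enumerate}
\item $S\to S_\pfd$ is an isomorphism over $U$, and $J_\pfd\subset\cE(S_\pfd/R)$.
\item If $S$ is the integral closure of $R$ in $\Gamma(Y,\mathcal O_Y)$ for a finite \'etale map $Y\to U$, then $S\to S_\pfd$ is a $J_\pfd$-almost isomorphism. In particular, $J_\pfd\subset\cE(S/R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
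$(1)$: Cover $U$ by finitely many open sets $D(h_i)$, with $h_i\in J$, on each of which $S$ has constant rank. The ideals $J$ and $(h_i)_i$ have the same radical, so $J_\pfd=\sum(h_i)_\pfd$ by Lemma \ref{sum}. Thus we may assume that $J=(h)$ and that $S[\frac1h]$ has constant rank $r$. Put $\fa:=(h)_\pfd$. It is idempotent by Corollary \ref{idempotent}. If $r=0$, then $\fa S_\pfd=0$ and the assertion is clear. So let $r\ge1$.

There is a finite and finitely presented $R$-algebra $S_1$ with a map $S_1\to S$ that is bijective after inverting $h$. Indeed, choose elements of $S$ generating $S[\frac1h]$, and impose monic equations for them together with finitely many further relations. By Theorem \ref{BS}(2) and Lemma \ref{basic}(2), we may replace $S$ by $S_1$. The first assertion is then part of Theorem \ref{BS}(3).

Let $G$ be the symmetric group on $r$ letters and let $H$ be the stabilizer of the first letter. In $\Spec S^{\otimes r}[\frac1h]$, the complement $Z$ of the partial diagonals is open and closed. It is a $G$-torsor over $R[\frac1h]$ and, through the first projection, an $H$-torsor over $S[\frac1h]$. Let $T_0$ be the quotient of $S^{\otimes r}$ by a finitely generated $G$-stable ideal that defines $Z$ after inverting $h$. Put $T:=(T_0)_\pfd$. By the universal property, $T$ is also the perfectoidization of $T_0\otimes_SS_\pfd$. Applying Theorem \ref{BS}(3) over $R$ and over $S_\pfd$, we find that
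$$R\to T^G\qquad\text{and}\qquad S_\pfd\to T^H$$
are $\fa$-almost isomorphisms.

Let $1\ne\sigma\in G$, and let $\tau$ be a power of $\sigma$ of prime order. Since $Z$ is a torsor, the ideal $I_\tau\subset T$ contains a power of $h$. By Theorem \ref{fixed}, we get $\fa T\subset I_\tau\subset I_\sigma$. By Lemma \ref{galois}, there is $N$ such that $\ep^N\in\cE(T^H/T^G)$ for all $\ep\in\fa$. These powers generate $\fa$, by Corollary \ref{idempotent}. So $T^H$ is $\fa$-almost finite \'etale over $T^G$, and Lemma \ref{basic}(2) completes the proof of $(1)$.

$(2)$: For $h\in J$, we have $S[\frac1h]=\Gamma(Y\times_UD(h),\mathcal O_Y)$. So $(1)$ applies, and the inclusion of $S$ extends to a map $\rho:S_\pfd\to\Gamma(Y,\mathcal O_Y)$. In particular $S\to S_\pfd$ is injective. An element $b\in\Ker\rho$ is killed by a power of $J$. Applying Theorem \ref{BS}(2) over $S_\pfd$ to the quotient map $S_\pfd\to S_\pfd/(b)$, we see that $J_\pfd b=0$.

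Let $\ep\in J_\pfd$ and $b\in S_\pfd$. By $(1)$ and Lemma \ref{basic}(1), $\ep b$ is integral over $R$. So $\rho(\ep b)\in S$, that is, $\ep b\in S+\Ker\rho$. Hence $J_\pfd^2=J_\pfd$ kills $S_\pfd/S$.
\end{proof}

Together with Corollary \ref{idempotent}, this proves Main Theorem \ref{M1}.

\begin{corollary}[Andr\'e's question]\label{andre}
Let $\mathcal A$ be a perfectoid algebra over a perfectoid field with a pseudouniformizer $\pi$. Let $g\in\mathcal A^\circ$ be a nonzero divisor, and suppose that $\pi$ and $g$ admit compatible systems of $p$-power roots. Let $\mathcal B'$ be a finite \'etale $\mathcal A[\frac1g]$-algebra. Then the ring $\mathcal B^\circ\subset\mathcal B'$ of \cite[Th\'eor\`eme 0.3.1]{An18} is $(\pi g)^{\frac1{p^\infty}}$-almost finite \'etale over $\mathcal A^\circ$.
\end{corollary}

\begin{proof}
By loc.\ cit., $\mathcal B^\circ$ is almost isomorphic to the integral closure of $g^{-\frac1{p^\infty}}\mathcal A^\circ$ in $\mathcal B'$, and hence to that of $\mathcal A^\circ$. Apply Theorem \ref{purity}(2) with $R=\mathcal A^\circ$ and $J=(\pi g)$. The radical ideal $J_\pfd$ contains all roots of $\pi g$.
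\end{proof}

\begin{remark}\label{sharp}
Let $R$ be a domain, $J\ne0$ and $S=R/J$. Then $\cE(S_\pfd/R)=J_\pfd$ by \eqref{cyclic}. So the ideal in Theorem \ref{purity}(1) cannot be enlarged in general.
\end{remark}

\subsection{Witt-perfect rings}
A $p$-torsion free ring $A_0$ is Witt-perfect if and only if Frobenius is surjective on $A_0/(p)$ and every element of $pA_0$ is a $p$-th power modulo $p^2$ \cite[Theorem 3.2]{DK14}. If moreover $A_0$ is integrally closed in $A_0[\frac1p]$, then its $p$-adic completion is a $p$-torsion free perfectoid ring, by \cite[Proposition 3.16]{NS20} and \cite[Lemma 3.20]{BMS18}.

\begin{theorem}\label{witt}
In the situation of Main Theorem \ref{M3}, the conditions $(a)$ and $(b)$ are equivalent. If they hold, then the $p$-adic completion $\widehat{B_0}$ is $I$-almost isomorphic to a perfectoid ring.
\end{theorem}

\begin{proof}
The implication $(a)\Rightarrow(b)$ follows by base change. Assume $(b)$. Put $R:=\widehat{A_0}$, $S:=B_0\otimes_{A_0}R$ and $T:=S_\pfd$. For $h\in I$, Theorem \ref{purity}(1) with $J=(h)$ gives $S[\frac1h]=T[\frac1h]$ and $h\in\cE(T/R)$. So $T$ is $I$-almost finite \'etale over $R$. In particular, $I$ kills the $p$-power torsion of $T$. By Lemma \ref{rigid}, $S[\frac1p]\to T[\frac1p]$ is an $I$-almost isomorphism.

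We claim that $B_0/(p^n)\to T/(p^n)$ is injective for all $n$. Let $b\in B_0$ map into $p^nT$. Let $V$ be a valuation ring over $B_0$ with algebraically closed fraction field. Its $p$-adic completion $\widehat V$ is perfectoid, so $B_0\to\widehat V$ factors through $T$. Hence $b\in p^nV$. By the valuative criterion, $b/p^n$ is integral over $B_0$, so it lies in $B_0$.

Next we claim that $I$ kills the cokernel of this map. Let $c\in T$ and $\ep\in I$. For some $N$, the element $p^N\ep c$ is the image of some $s\in S$. Write $s=b+p^{N+n}s'$ with $b\in B_0$ and $s'\in S$. By the injectivity, $b=p^Nb'$ with $b'\in B_0$. Then $\ep c-b'-p^ns'\in T$ is killed by $p^N$, hence by $I$. Since $I=I^2$, the claim follows.

Passing to the limit, we see that $\widehat{B_0}\to T$ is an $I$-almost isomorphism. So $\widehat{A_0}\to\widehat{B_0}$ is $I$-almost finite \'etale. By Proposition \ref{stardagger}, $A_0\to B_0$ satisfies $(\dagger)$ for $t=p$. Theorem \ref{decompletion} now gives $(a)$.
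\end{proof}

\subsection{Completeness is necessary}
By Theorem \ref{purity}(2), the normalization of a perfectoid ring in a cover that is \'etale outside $pg=0$ is always almost finite \'etale. We show that this fails for Witt-perfect rings.

Let $\ell\ne p$ be a prime, let $K=\overline{\mathbb Q}_p$, and let $V$ be the valuation ring of $K$. In $V[x,y]$, put $g_1:=x+y$, $g_2:=x+2y$ and $g:=g_1g_2$. Consider the fields
$$L_0:=K\big(x^{\frac1{p^\infty}},y^{\frac1{p^\infty}},g^{\frac1{p^\infty}}\big)\ \subset\ L:=L_0(w),\qquad w^\ell=g_1.$$
Let $A_0$ and $B_0$ be the integral closures of $V[x,y]$ in $L_0$ and $L$. Then $B_0$ is the integral closure of $A_0$ in the finite \'etale $A_0[\frac1{pg}]$-algebra $A_0[\frac1{pg}][w]$. Put $I:=(pg)^{\frac1{p^\infty}}A_0$.

\begin{theorem}\label{counter}
The ring $A_0$ is Witt-perfect. However, the following assertions hold.
\begin{enumerate}
\item The Frobenius endomorphism of $B_0/(p)$ is not $I$-almost surjective.
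\item $A_0/(p)\to B_0/(p)$ is not $I$-almost finite \'etale.
\end{enumerate}
\end{theorem}

\begin{proof}
The field $L$ is a Kummer extension of $K(x,y)$. Its eigenspaces under the Galois group are the lines spanned by the monomials
$$M=x^ay^bg^cw^i\qquad(a,b,c\in\mathbb Z[\tfrac1p],\ i\in\mathbb Z).$$
The orders of $M$ along the four distinct primes $x,y,g_1,g_2$ of $K[x,y]$ are $a$, $b$, $c+\frac i\ell$, $c$. The Galois-stable ring $B_0[\frac1p]$ is the sum of its intersections with these lines. So it is spanned over $K[x,y]$ by the monomials whose four orders are nonnegative. Likewise, $A_0[\frac1p]$ is spanned by those with $i=0$.

Thus $A_0$ is the integral closure of $P:=V[x^{\frac1{p^\infty}},y^{\frac1{p^\infty}},g^{\frac1{p^\infty}}]$ in $P[\frac1p]$. Frobenius is surjective on $P/(p)$. By \cite[Proposition 2.1.8]{CS24}, the $p$-root closure $C\subset A_0$ of $P$ in $P[\frac1p]$ has perfectoid completion. So Frobenius is surjective on $C/(p)$. For $f\in A_0$, there is $n$ with $p^nf^j\in P$ for all $j$, and hence $p^{n/p^k}f\in C$ for all $k$. Therefore Frobenius is $(p)^{\frac1{p^\infty}}$-almost surjective on $A_0/(p)$. By \cite[Corollary 3.6]{NS20} it is surjective. As $p^{1/p}\in A_0$, the ring $A_0$ is Witt-perfect.

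Let $\sigma$ generate $\operatorname{Gal}(L/L_0)$, so that $\sigma(w)=\zeta w$ with $\zeta-1\in V^\times$. Let $\nu$ be an extension to $L$ of the Gauss valuation with $\nu(p)=\nu(x)=\nu(y)=1$. It is nonnegative on $B_0$. We claim that
\begin{equation}\label{gap}
\nu(\sigma(f)-f)\ge1/\ell\qquad\text{for all } f\in B_0.
\end{equation}
The element $\sigma(f)-f$ is a $K[x,y]$-linear combination of monomials $M$ with nonnegative orders and $i\neq0$. The degree of such an $M$ satisfies
$$a+b+c+(c+\tfrac i\ell)\ge|i|/\ell\ge1/\ell.$$
So every extension to $L$ of the $(x,y)$-adic order of $K(x,y)$ takes a value $\ge1/\ell$ on $\sigma(f)-f$. Let $X^n+\sum_jr_jX^{n-j}$ be the minimal polynomial of $\sigma(f)-f$ over $K(x,y)$. Then $r_j$ lies in $V[x,y]$ and has $(x,y)$-adic order $\ge j/\ell$. Hence $\nu(r_j)\ge j/\ell$, which proves \eqref{gap}.

Take $\ep:=(pg)^{1/p^k}$ with $\nu(\ep)=3/p^k<1/\ell$. Then
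\begin{equation}\label{small}
\nu\big(\ep(\sigma(w)-w)\big)=\nu(\ep)+1/\ell<2/\ell\le\nu(p).
\end{equation}
If $\ep w\equiv f^p\pmod{pB_0}$, then $\ep(\sigma(w)-w)\equiv(\sigma(f)-f)^p\pmod{pB_0}$. This contradicts \eqref{gap} and \eqref{small}. As $k$ can be arbitrarily large, $(1)$ follows.

Suppose that $\ep$ has a diagonal element modulo $p$. Let $f\in B_0$ lift its image under $b\otimes b'\mapsto b\sigma(b')$. Then $f\equiv\ep$ modulo $I_\sigma+pB_0$, so $\nu(f)=\nu(\ep)$ by \eqref{gap}. Moreover, $f(\sigma(w)-w)\in pB_0$. This contradicts \eqref{small} and proves $(2)$.
\end{proof}

For every $h\in I$, the map $A_0[\frac1h]\to B_0[\frac1h]$ in this example is finite \'etale. So the last assertion of Main Theorem \ref{M3} follows.

\begin{remark}\label{NSremark}
Normalization commutes with ind-\'etale base change. So the example persists after Zariskization or henselization along $(p)$, neither of which changes the reductions modulo $p$.

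Let us invert $1+p\mathbb Z_p[x,y]$. Then $A_0$ becomes a $p$-adically Zariskian, normal, Witt-perfect $V$-algebra. It is torsion free and integral over a Noetherian normal domain in which $(p,g)$ has height $2$. It is completely integrally closed, so $g^{-\frac1{p^\infty}}A_0=A_0$. These are the hypotheses of \cite[Main Theorem 2]{NS23}, as stated in the arXiv version. The conclusions asserted there include the two properties excluded by Theorem \ref{counter}. Hence that statement needs an additional hypothesis, such as $(b)$ in Main Theorem \ref{M3}. We make no claim about the other results of \cite{NS23}.
\end{remark}

\section{Appendix: A historical remark on ramified almost purity}

Almost purity goes back to Tate and Faltings, and it was proved for perfectoid algebras by Scholze \cite{Sch12} and Kedlaya--Liu \cite{KL15}. Versions without completeness are due to Davis--Kedlaya \cite{DK15}, Nakazato--Shimomoto \cite{NS20} and, for formal perfectoid rings, Gabber--Ramero \cite{GR18}. In these versions the branch locus lies in $V(p)$. The decompletion argument of \S 4 follows the pattern of \cite{NS20}, which in turn draws on the gluing lemma of Beauville and Laszlo \cite{BL95}.

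Andr\'e \cite{An18} was the first to allow an arbitrary discriminant, and he identified almost finite generation as the obstacle to removing the reduction modulo $p^n$. Bhatt and Scholze \cite{BS22} treated arbitrary perfectoid rings and finitely generated ideals, using almost mathematics with $p$-completed tensor products. Their theorem is an input to ours, and the reduction to Galois covers is taken from these two papers. The closest finiteness results known to us are \cite[Proposition 2.4.7]{CLMST} and its refinement in \cite{IN26b}. They show, under suitable hypotheses, that the cone of $S\to S_\pfd$ is killed by a fixed power of an equation of the branch locus. The fact that $J$-torsion in a perfectoid ring is killed by $J_\pfd$, used in Theorem \ref{purity}(2), is a theorem of \cite{IN26a}. Proposition \ref{lacunary} is similar in spirit to Cohen's factorization theorem for Banach algebras \cite{Co59}, although no approximate identity is available here.

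\end{document}
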